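\documentclass[12pt,a4paper,abstracton]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Closed aspherical manifolds which are not enlargeable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge4$ we construct a closed, smooth, aspherical manifold which is not enlargeable. In particular, its universal cover is neither hyperspherical nor hypereuclidean. This answers a question of Engel.

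The four-dimensional example is a Dehn filling of a reflection manifold. The fillings force its fundamental group to be generated by elements which almost preserve the uniform measures on a sequence of expanders.
\end{abstract}

\tableofcontents

\section{Introduction}

We first recall the notions of largeness that appear in our result. A closed orientable Riemannian $n$-manifold $M$ is \emph{enlargeable} if for every $\varepsilon>0$ some connected covering of $M$ admits an $\varepsilon$-Lipschitz map to $S^n$ which is constant outside a compact set and has non-zero degree \cite{GL,BH}. The covering may be infinite and need not be spin. If the universal cover $\widetilde M$ works for every $\varepsilon$, it is \emph{hyperspherical}. This is the case if $\widetilde M$ is \emph{hypereuclidean}, i.e., admits a proper Lipschitz map to $\IR^n$ of non-zero degree. None of these properties depends on the metric of $M$.

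\begin{mainthm*}
For every $n\ge4$ there is a closed, orientable, smooth, aspherical $n$-manifold which is not enlargeable.
\end{mainthm*}

\paragraph{Application A} In \cite[Question C]{Engel} Engel asks for an aspherical manifold which is not hypereuclidean. The main theorem provides more:
\begin{center}
\emph{There are closed aspherical manifolds whose universal covers are not hyperspherical, and hence not hypereuclidean.}
\end{center}

\paragraph{Application B} Engel's wrong way maps show that essentialness passes from a suitable submanifold to the ambient manifold, and he asks whether other notions of largeness do so too. Our four-dimensional example contains a $\pi_1$-injective $2$-torus with trivial normal bundle, so the hypotheses of his main theorem hold. We conclude:
\begin{center}
\emph{Enlargeability, hypersphericity and hypereuclideanness do not pass from the submanifold to the ambient manifold, even in codimension two and even if both are aspherical.}
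\end{center}

\paragraph{Outline} A slowly varying map to a sphere is almost constant on most of an expander. In Section~\ref{sec:graph} we describe relations which place a chain of expanders in a group, so that left translation by certain \emph{root letters} hardly changes the averages over them. If the root letters generate $\pi_1M$, averaging contracts every slowly varying map on every covering of $M$.

In Section~\ref{sec:group} we realize these relations in a group $G$ with a finite aspherical presentation. The reflection trick embeds $G$ in the fundamental group of an aspherical $4$-manifold, but it adds many generators. In Section~\ref{sec:manifold} we therefore leave a large number of toral boundary components, and we choose Dehn fillings after which the root letters generate. The group $G$ does not survive the filling, and the usual Dehn filling theorems do not apply. We prove asphericity directly in Section~\ref{sec:asph}.

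\subsection{Related results by other authors}

Enlargeability was introduced by Gromov and Lawson as an obstruction to positive scalar curvature, and closed manifolds of non-positive curvature are enlargeable \cite{GL}. For aspherical manifolds there is the following result of Dranishnikov.

\begin{thm*}[\cite{Dr}]
If $M$ is closed and aspherical and $\pi_1M$ has finite asymptotic dimension, then $\widetilde M\times\IR^d$ is hypereuclidean for some $d$.
\end{thm*}

Dranishnikov--Ferry--Weinberger \cite{DFW} found uniformly contractible metrics on Euclidean space which are not mod $p$ hypereuclidean. These do not cover closed manifolds. The closest earlier result for closed manifolds known to us is due to Brunnbauer and Hanke, who point out that their examples are not aspherical.

\begin{thm*}[\cite{BH}]
For every $n\ge4$ there is a closed, rationally essential $n$-manifold which is not enlargeable.
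\end{thm*}

Engel suggested that the answer to his question should come from expanders and from the following theorem of Sapir, which we will use.

\begin{thm*}[\cite{Sapir}]
A finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.
\end{thm*}

Here a presentation is aspherical if its $2$-complex is. Sapir combined this with the reflection trick of Davis \cite{Davis} to obtain closed aspherical manifolds containing expanders. We need more than the presence of expanders, since we must move the whole fundamental class onto them.

Several further ideas have precursors. Expanders in groups and the use of random labels go back to Gromov \cite{Gromov}, and the labelling in Lemma~\ref{lem:colour} follows Osajda \cite{Osajda}. Averaging over expanders joined by matchings is also the mechanism of the recent counterexample to the coarse Novikov conjecture \cite{OAI}, which concerns a disjoint union of finite graphs. Distributing relators among several subgroups is inspired by Brown--Leary \cite{BL}, and our diagram arguments are in the style of Ol'shanskii \cite{Ol}. For Dehn filling in higher dimensions see \cite{FM,Osin}. Finally, the idea of collapsing a finitely presented overgroup onto an exotic subgroup is attributed to Rips in \cite[Section 1]{Sapir}.

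Our examples do not affect the conjecture that closed aspherical manifolds have no metric of positive scalar curvature, of which a proof is given in \cite{OAI2}. They show that it cannot be deduced from enlargeability.

\section{Averaging over expanders}\label{sec:graph}

In this section we construct a labelled graph and prove the criterion by which we will show that a manifold is not enlargeable.

\subsection{A labelled graph}

The fifteen \emph{root letters} are
\[\cC=\{c_j,c_j',z_j: 0\le j\le3\}\cup\{w_1,w_2,w_3\}.\]
Put $\gamma=1/50$ and $\lambda=\gamma/240$. Let $t_0$ be an integer which is large compared to all absolute constants below. All choices in this subsection are made computably.

By \cite{LPS}, for each $t\ge t_0$ there is a connected $6$-regular graph with vertex set $V_t$, where $2^t\le|V_t|\le2^{t+5}$, whose girth is at least $t/4$ and whose Laplacian has spectral gap at least $6-2\sqrt5>1$. We orient its edges along an Euler circuit. The vertices in $V_t$ have \emph{level} $t$.

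Start with the disjoint union of these expanders. For $t=t_0,t_0+1,\dots$ add sixteen \emph{matchings}: one from $V_t$ to $V_{t+1}$, and for each $c\in\cC$ one from $V_t$ to itself. A matching consists of $2^{t-2}$ oriented edges with distinct initial vertices and distinct terminal vertices. We add these edges one at a time, always joining vertices at distance greater than $t/10$ in the graph built so far. This is possible because all degrees are at most $38$, so that balls of radius $t/10$ have fewer than $2^{t-1}$ vertices.

Call the result $\Theta'$. By considering the edge that was added last, we see that an embedded cycle through a vertex of level $t$ has length at least $(t-1)/10$.

\begin{lem}\label{lem:colour}
There is a computable proper edge colouring of $\Theta'$ by finitely many colours with the following property. Let $e_1\cdots e_\ell$ and $e_1'\cdots e_\ell'$ be reduced paths with the same sequence of colours and with $e_i\ne e_i'$, as unoriented edges, for all $i$. Then $\ell\le\lambda t/4$ for every level $t$ that they visit.
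\end{lem}

\begin{proof}
Call two paths of equal length \emph{separate} if $e_i\neq e_i'$ for all $i$. Let $\Theta_j$ be the subgraph on the levels in $[2^j,2^{j+3})$, and put $\ell_j=\lceil\lambda2^j/4\rceil$. Fix a residue modulo $3$. The non-empty $\Theta_j$ with $j$ in this residue class are disjoint. We colour them in turn with $q$ colours, so that for $i\le j$ no path of length $\ell_i$ in $\Theta_j$ has the same colours as a separate path in $\Theta_i$.

To do so, colour $\Theta_j$ at random. A forbidden coincidence of length $\ell=\ell_i$ has probability at most $q^{-\ell/2}$. Indeed, both paths are embedded, so the $\ell$ equalities form a graph without loops and of degree at most two, and at least half of them are independent. The event depends on at most $2\ell$ edges. Each edge is involved in at most $C^\ell$ such events for an absolute constant $C\geq 2$, because $\log|\Theta_i|=O(\ell_i)$. The Lov\'asz local lemma, with weight $(2C)^{-\ell}$ for events of length $\ell$, gives an admissible colouring when $q\ge(32C)^2$. It can be found by a finite search.

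Give the remaining edges a dummy colour. Take the product of the three colourings so obtained and a proper one. Suppose two separate paths with the same colours have length greater than $\lambda t/4$, where $t$ is their least level. Pass to corresponding subpaths of length $\lfloor\lambda t/4\rfloor+1$, one of which visits level $t$. Each of them crosses at most one of the thresholds $2^j$. So for one residue they lie in some $\Theta_i$ and $\Theta_j$ with $2^i\le t$ and $i\le j$. This is a contradiction.
\end{proof}

We now define the graph $\Theta$. Subdivide each edge of $\Theta'$ into three, giving the new vertices the smaller of the two adjacent levels. Add a vertex of level $0$, the \emph{root}, and join it to a vertex of $V_{t_0}$ by a path of length $t_0+1$, the \emph{stem}. Its last but one vertex has level $t_0$, and the earlier ones have levels $0,\dots,t_0-1$. At this last but one vertex attach, for each $c\in\cC$, a cycle of length $2t_0$. These \emph{petals} lie at level $t_0$.

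Label every edge of the stem and of the petals by a new letter. Let $\cS$ be the set of petal letters and their inverses. A subdivided edge of colour $\kappa$ is labelled $u_\kappa\,s\,u_\kappa'$, where $u_\kappa,u_\kappa'$ are new letters and $s\in\cS$. On the matchings $s$ is arbitrary. On the Euler circuit of $V_t$ we choose the letters $s$ so that the following holds for some $r_t\to\infty$.
\begin{itemize}
\item[(E)] Choose $r_t$ consecutive edges of the circuit at random. The law of their labels is within $1/r_t$, in total variation, of the law in which the colours are kept and the letters $s$ are replaced by independent uniform ones.
\end{itemize}
For fixed $r$, a random choice satisfies this with $r_t=r$ once $t$ is large, by Chebyshev's inequality. So we may search for the largest possible $r_t\le t$.

The following properties are immediate from the construction. For the last one, note that two consecutive letters from $\cS$ occur only in the petals.
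\begin{itemize}
\item[($\Theta$1)] Different edges carrying the same letter are disjoint.
\item[($\Theta$2)] The ball of radius $\gamma t$ around a vertex of level $t\ge t_0$ is a tree and misses the root.
\item[($\Theta$3)] Two different reduced paths with the same label contain no edge of the stem, and their length is at most $\lambda t$ for every level $t$ that they visit.
\end{itemize}

To each oriented edge $e$ we assign a \emph{holonomy} $\beta(e)$. It is $c$ on one edge of the petal of $c$ and on the middle third of each edge in a matching of $c$. It is trivial on all other edges. Choose a computable spanning tree on which the holonomy is trivial, and let $p_v$ be the label of the tree path from the root to $v$.

\begin{defn}
A \emph{realization} of $\Theta$ in a group assigns group elements to the root letters and to the finitely many letters of $\Theta$, such that
\begin{equation}\label{eq:rel}
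p_v\cdot\operatorname{label}(e)=\beta(e)\cdot p_{v'}\qquad\text{for every edge $e$ from $v$ to $v'$.}
\end{equation}
\end{defn}

\subsection{A criterion for smallness}

Assume that $\Theta$ is realized in a group $B$ which is generated by the root letters. By \eqref{eq:rel}, the stem conjugates each root letter to a word of even length in $\cS$. So $B$ is also generated by the elements $s^{-1}s'$ with $s,s'\in\cS$.

\begin{lem}\label{lem:mix}
Let $\Omega$ be a transitive right $B$-set. Let $h\colon\Omega\to\IR$ be finitely supported, with sum zero if $\Omega$ is finite. Then $|V_t|^{-1}\sum_{v\in V_t}h(xp_v)\to0$ as $t\to\infty$, uniformly in $x\in\Omega$.
\end{lem}

\begin{proof}
Fix any sequence of colours, and let $g_i=u_{\kappa_i}s_iu'_{\kappa_i}$ with independent uniform $s_i\in\cS$. All estimates below are uniform in the colours.

The averaging operator $\phi\mapsto\mathbb E\,\phi(\,\cdot\,g_i)$ does not increase the supremum norm. It decreases $\|\phi\|_2^2$ by $\frac12\mathbb E\|\phi'-\phi'(\,\cdot\,s^{-1}s')\|_2^2$, where $\phi'$ is a translate of $\phi$. Suppose that $|\phi'(x)|\ge\delta$ and $\|\phi\|_2\le\|h\|_2$, and that $\phi$ has sum zero if $\Omega$ is finite. Then within distance $4\|h\|_2^2/\delta^2+1$ of $x$ in the Schreier graph there is a point where $\phi'$ has changed by at least $\delta/2$. So the decrease is bounded below in terms of $\delta$ and $\|h\|_2$.

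It follows that $\sup_{y,i}|\mathbb E\,h(yg_{i+1}\cdots g_{i+j})|\to0$ as $j\to\infty$. Expanding the square gives
\[\mathbb E\Big(\sum_{i<j\le r}h(yg_{i+1}\cdots g_j)\Big)^2=o(r^2),\]
uniformly in $y$ and $i$; here the sum is over $j$. For every $x\in\Omega$ we have
\[\Big(\sum_{i\le r}h(xg_1\cdots g_i)\Big)^2\le r\|h\|_\infty^2+2\|h\|_\infty\sum_{i\le r}\sum_{y\in\operatorname{supp}h}\Big|\sum_{i<j\le r}h(yg_{i+1}\cdots g_j)\Big|.\]
The right side does not depend on $x$ and has expectation $o(r^2)$. Hence
\[\mathbb E\,\sup_x\Big|\frac1r\sum_{i\le r}h(xg_1\cdots g_i)\Big|\longrightarrow0.\]
By \eqref{eq:rel}, the average in the statement is a mean of such expressions over all windows of length $r_t$ in the Euler circuit. Now apply (E).
\end{proof}

\begin{prop}\label{prop:small}
Let $M$ be a closed connected Riemannian manifold. Suppose that $\Theta$ is realized in $B=\pi_1M$ and that the root letters generate $B$. For every $d\ge0$ there is an $\varepsilon>0$ with the following property.

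Let $f$ be an $\varepsilon$-Lipschitz map from a connected covering of $M\times T^d$ to a unit sphere, constant outside a compact set. Then $f$ is homotopic, with compact support, to a map which factors through a covering of $T^d$.
\end{prop}

\begin{proof}
Let $\Omega=H\backslash(B\times\IZ^d)$ be the fibre of the covering over the base point. Regard $f$ as a map to Euclidean space and put
\[F_t(x)=|V_t|^{-1}\sum_{v\in V_t}f(xp_v),\qquad x\in\Omega.\]
The function $v\mapsto f(xp_v)$ varies by $O(\varepsilon)$ along each edge of the expander. By the spectral gap, its mean square deviation from $F_t(x)$ is $O(\varepsilon^2)$. So $|F_t(x)|=1-O(\varepsilon)$, and the average over any subset of $V_t$ of density at least $2^{-8}$ is $F_t(x)+O(\varepsilon)$.

Apply this to the two ends of a matching and use \eqref{eq:rel}. We get
\[F_{t+1}(x)=F_t(x)+O(\varepsilon),\qquad F_t(xc)=F_t(x)+O(\varepsilon)\quad(c\in\cC),\]
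uniformly in $t$ and $x$. The second estimate also holds for the generators of $\IZ^d$, since they are central. Moreover $F_{t_0}=f+O(\varepsilon)$ on $\Omega$.

By Lemma~\ref{lem:mix}, $F_t$ converges uniformly to a function $F_\infty$ which is constant on $B$-orbits. On a finite orbit it is the mean of $f$, and on an infinite orbit it is the value of $f$ at infinity. If $\Omega$ is infinite, then $F_t$ and $F_\infty$ equal this value outside finite sets.

Extend these functions to the covering by means of a product of invariant, compactly supported partitions of unity on $\widetilde M$ and $\IR^d$. For small $\varepsilon$ and large $t$, the linear homotopies between consecutive terms of $f,F_{t_0},F_{t_0+1},\dots,F_t,F_\infty$ avoid the origin. We may therefore project them to the sphere. The extension of $F_\infty$ depends only on the coordinate in $\IR^d$.
\end{proof}

\section{A finitely presented realization}\label{sec:group}

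We now realize $\Theta$ in a group with a finite aspherical presentation. Sapir's theorem would give this at once, but we also need control over diagrams. For this reason we cut the relators into small tiles and apply his theorem to each type of tile separately.

\subsection{Tiles}

Put $y_j=c_jc_j'$, and let $R$ be the presentation complex of $\langle\cC\mid[y_j,z_j],\ 0\le j\le3\rangle$. It is aspherical, and $\pi_1R$ is the free product of the four groups $\langle y_j,z_j\rangle\cong\IZ^2$ and a free group.

Identify the root of $\Theta$ with the vertex of $R$. For each edge $e$ outside the spanning tree, attach a disc along the loop which expresses \eqref{eq:rel}. The resulting complex $Y$ collapses onto $R$.

If this loop has length $\ell$, we subdivide the disc into a cylinder of $\ell\times\ell$ squares, capped by an $\ell$-gon triangulated in a zigzag. The cells of this subdivision are \emph{tiles}, and its interior edges are \emph{tile edges}. An \emph{excursion} is a reduced path of tile edges which meets the boundary of its disc exactly in its endpoints. It has at least three edges. It is homotopic in the disc to a boundary path which is no longer than itself: either it can be projected down the cylinder, or it has length at least $\ell$.

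Let $L_0$ be the absolute constant determined in the proof of Lemma~\ref{lem:count}. Colour the tiles with finitely many colours, so that different tiles of one disc within distance $L_0$ have different colours. The \emph{type} of a tile consists of its colour and, if it has an edge on the boundary of the disc, the letter on this edge. We admit all such pairs as types, even if they do not occur.

Give each tile edge a new letter of its own. Let $X$ be the complex with one vertex, one edge for each letter, and the same $2$-cells as $Y$. There is a labelling map $Y\to X$, and $\Theta$ is realized in $\pi_1X$.

For each type $P$, choose two letters $w,w'\in\{w_1,w_2,w_3\}$ different from the letter of $P$. Let $X_P\subset X$ consist of the tiles of type $P$, their edges, the letter of $P$, and $w,w'$. A tile letter lies in at most one tile of type $P$, so $X_P$ collapses to a graph. Note that no $X_P$ contains both $c_j$ and $c_j'$.

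\subsection{Diagrams}

Let $Q\subset S^2$ be a compact connected subsurface with a map to $X$, and fix a point $\infty\in S^2$, outside $Q$ unless $Q=S^2$. Suppose $\partial Q$ is divided into \emph{sides}. Each is either a \emph{root side}, mapped to an edge loop in $R$, or a \emph{$P$-side}, mapped to an edge loop in some $X_P$. We allow homotopies which fix the root sides and move each $P$-side in $X_P$ relative to its endpoints.

\begin{defn}
A \emph{diagram} is a map in this homotopy class together with a decomposition $Q=Q_0\cup Q_1$ along disjoint circles, where $\partial Q\subset Q_0$, and a lift of the map on $Q_1$ to $Y$. We require that $Q_0$ maps to the $1$-skeleton and that $\partial Q_1$ lifts to edge loops.

A \emph{strand} is a maximal non-constant part of $\partial Q_1$ whose interior avoids $R$. So it is a closed path avoiding the root, or a path from the root to the root. A \emph{band} is an arc in the preimage in $Q_0$ of the midpoint of a non-root edge of $X$.
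\end{defn}

Diagrams exist by transversality. Every edge of a strand is joined by a band to a strand or to a $P$-side. We always take a diagram in which the total length of the strands is minimal. This has three consequences.
\begin{itemize}
\item[(M1)] No band joins two passages through the same edge of $Y$. Otherwise we could add the band to $Q_1$. In particular, every tile edge of a strand is joined to a $P$-side.
\item[(M2)] No strand contains a subpath $e\,\omega\,\bar e$ with $\omega$ null-homotopic in $Y$. Otherwise we could split off a disc bounded by $\omega$ and drop $e$ and $\bar e$. In particular, strands are reduced.
\item[(M3)] Suppose a tile edge of a strand is joined to a $P$-side. By pushing this side across the tile of type $P$ containing the edge, we can replace the edge by any path in the boundary of this tile with the same endpoints. No collection of such replacements, followed by cancellations, can shorten the strands.
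\end{itemize}

Consider a disc in $S^2\setminus\{\infty\}$ which is bounded by one band and one subarc of a strand, or by two bands and two such subarcs, and which lies on the $Q_0$-side of these subarcs. We call it a \emph{pocket} if its interior contains a strand or a component of $\partial Q$, and \emph{empty} otherwise.

\begin{lem}\label{lem:count}
Let $\Delta$ be either the whole sphere or a pocket, and suppose that $\Delta$ contains no smaller pocket. Let $\nu$ be the number of sides in $\Delta$, and $L$ the total length of the strands in its interior. Then $L\le C\nu$ for an absolute constant $C$, and $L=0$ if $\nu\le1$.
\end{lem}

\begin{proof}
We consider only bands with at least one end on a strand in the interior of $\Delta$. Let $\sigma\ge1$ be the number of these strands, and let $A$ be the number of their edges which are joined to $P$-sides.

\emph{Step 1: bundles.} No empty disc is bounded by a single band. An innermost one would give two consecutive edges with inverse labels, contrary to ($\Theta$1) and (M2). Hence in an empty disc bounded by two bands, the two subarcs are joined edge by edge. So the bands between strands form \emph{bundles} of parallel bands. By (M1), a bundle identifies the labels of two different reduced paths in $\Theta$, and ($\Theta$3) applies to it.

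Contract each strand, and each of the at most two boundary subarcs of $\Delta$, to a point. The bundles are the edges of a graph with planar components. The bundles between two given strands cut the sphere into bigons. Such a bigon is a pocket unless it contains $\infty$ or the $Q_1$-side of one of the two strands. So there are at most three of these bundles. Similarly, there is at most one bundle from a strand to itself. A simple planar graph can be oriented with out-degrees at most five. We can therefore assign each bundle to one of its ends, so that no vertex receives more than $20$.

\emph{Step 2: $L\le10A$.} Call a strand $\omega$ \emph{thin} if $|\omega|<\gamma t$ for some level $t\ge t_0$ that it visits. Replace the excursions of a thin strand by boundary paths which are no longer. The result has length less than $\gamma t$, so it cannot reach the root. It is therefore a closed path in a tree, by ($\Theta$2), and its edges cancel in pairs. By (M2), two original edges of $\omega$ never cancel each other. So at least half of the edges of $\omega$ are tile edges. By (M1), the thin strands have total length at most $2A$, and the bundles touching them account for at most $4A$ edges.

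By ($\Theta$3), any other bundle has length at most $(\lambda/\gamma)|\omega|$ for each interior strand $\omega$ at its ends. Those assigned to interior strands have total length at most $20(\lambda/\gamma)L$. Those assigned to the boundary of $\Delta$ have total length at most $40(\lambda/\gamma)L$. Together they account for at most $120(\lambda/\gamma)L=L/2$ edges. Hence $L\le A+4A+L/2$.

\emph{Step 3: $A\le d(\sigma+\nu)$ for an absolute constant $d$.} By Euler's formula, the bands from strands to $P$-sides fall into $O(\sigma+\nu)$ classes of parallel bands. Here two bands are parallel if they cut off a disc containing no strand and no component of $\partial Q$. As in Step 1, a class occupies a subpath of its strand, and all letters of this subpath lie in $X_P$.

By ($\Theta$1), a component of the subgraph of non-root edges with these letters is either the boundary of one tile, or one edge with several squares of type $P$ attached along it. (If the letter of $P$ is a root letter, the squares are attached at the root, where strands end.) By (M3), the subpath does not contain three consecutive tile edges of a tile of type $P$. So it has at most five edges. This proves the claim, and we put $L_0=40d$.

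\emph{Step 4: short strands.} We claim that a strand of length less than $L_0$ is joined to at least three different sides. Since $t_0$ is large, it contains a tile edge, by ($\Theta$2). So it contains an excursion or lies in the interior of one disc. Call this path $\eta$.

Suppose $\eta$ is joined to at most two sides. By the choice of types, it then lies in the union of at most two tiles, and (M3) applies to each of its edges with one of these tiles. Delete from each of the tiles one tile edge which is not shared with the other. What remains of their boundaries is a forest, and each component meets the boundary of the disc in a connected set of at most two edges. Use (M3) to move $\eta$ into this forest. It then cancels completely or reduces to at most two boundary edges. This contradicts minimality and proves the claim.

Planarity now shows that there are at most $2\nu$ short strands, and none if $\nu\le2$. Thus $\sigma\le L/L_0+2\nu$, and Steps 2 and 3 give $L\le L/4+30d\nu$. If $\nu\le1$, they give $L\le20d\sigma\le L/2$, which is impossible for $\sigma\ge1$.
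\end{proof}

\begin{cor}\label{cor:inj}
The complex $X$ is aspherical, and $R$ and all $X_P$ are $\pi_1$-injective in it.
\end{cor}

\begin{proof}
Take a diagram on a sphere, or on a disc with one side. A minimal pocket would have $\nu=0$ and contain a strand, so there is no pocket. Hence there are no strands at all. Since $Y$ deformation retracts onto $R$, the map is homotopic into the union of $R$ and the $1$-skeleton of $X$. This union is aspherical and retracts onto $R$, and the letters of any $X_P$ generate a free subgroup of its fundamental group freely.
\end{proof}

We will need one more feature of diagrams. The letter $c_j$ occurs twice in the relator $[y_j,z_j]$. Joining the two midpoints across the cell gives a two-sided circle in $R$, and the same holds for $c_j'$. These eight circles are disjoint.

Choose a retraction $Y\to R$ which sends every edge to the root or to a single edge. To obtain one, join the two edges carrying holonomy in each disc by a path in the dual graph of the tiling. Pull the eight circles back to $Q_1$ by this retraction, and to $Q_0$ by the given map. The resulting disjoint curves are the \emph{tracks}.

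A track ends on a side or on a strand, and each edge of a strand carries at most one endpoint. Since the retraction is a deformation retraction, a track between two sides is homotopic in $X$, relative to its endpoints, into its circle.

\subsection{The group}

The \emph{class} of a tile edge is the pair of types of its two tiles. There are finitely many classes, and the edges of one tile have different classes. Let $A_J$ be the free group on the tile letters of class $J$. For $P\in J$ it is a free factor of $\pi_1X_P$, because each tile can be collapsed from an edge of another class.

Enumerate the letters of class $J$, and embed $A_J$ in a free group $\langle a_J,b_J\rangle$ by sending the $i$th letter to $b_J^ia_Jb_J^{-i}$. Attach the mapping cylinders of these embeddings to $X$, obtaining $X'$. Attach those with $P\in J$ to $X_P$, obtaining $X_P'$. By Corollary~\ref{cor:inj}, these are aspherical graphs of spaces. The Bass--Serre tree of $X'_P$ embeds in that of $X'$, and $X_P'$ is $\pi_1$-injective.

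After substituting the codes for the tile letters, $X_P'$ becomes a recursive aspherical presentation on finitely many generators. Its group is a free product $H_P*\langle w,w'\rangle$. By Sapir's theorem, $H_P$ embeds in a group $E_P^0$ with a finite aspherical presentation. Form the HNN extension
\[E_P=\big\langle E_P^0*\langle w,w'\rangle,\ a_x\ \big|\ a_xwa_x^{-1}=w,\ a_xw'a_x^{-1}=x\big\rangle,\]
where $x$ runs over the non-trivial generators of $E_P^0$. Since $E_P^0$ is torsion-free, this presentation is aspherical too. The group $E_P$ is generated by $w$, $w'$ and the $a_x$, and $\langle a_x,w\rangle\cong\IZ^2$.

Finally, let $X''$ be $X'$ together with the mapping cylinders of all maps $X_P'\to BE_P$, and put $G=\pi_1X''$.

\begin{prop}\label{prop:G}
The group $G$ contains $\pi_1R$ and realizes $\Theta$. It is generated by $w_1,w_2,w_3$ and the $a_x$. It has a finite aspherical presentation whose relators include the $[y_j,z_j]$ and the $[a_x,w]$.
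\end{prop}

\begin{proof}
The space $X''$ is an aspherical graph of spaces, and every letter lies in some $E_P$. After the substitution of codes, $X'$ has finitely many edges. Each tile lies in exactly one $X_P'$, so it can be collapsed through the corresponding cylinder. What remains is a finite $2$-complex.
\end{proof}

\section{The manifold}\label{sec:manifold}

In this section we thicken the presentation complex of $G$ to a $4$-manifold and divide its boundary into mirrors and cusps. Then we reflect in the mirrors and fill the cusps.

\subsection{Mirrors and cusps}

Take the boundary connected sum of one $S^1\times D^3$ for each generator of $G$, and one \emph{block} $T^2\times D^2$ for each relator $[y_j,z_j]$ or $[a_x,w]$. Attach $2$-handles which identify the two circles of each block with the corresponding words, and $2$-handles for the other relators. We obtain a compact orientable $4$-manifold $N\simeq BG$. Each block has a \emph{standard lift} to $\widetilde N$, whose stabilizer is the given subgroup $\IZ^2$.

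In the boundary $T^2\times S^1$ of each block we reserve three consecutive layers $T^2\times I$, and we attach all handles away from them. The middle layer is a \emph{cusp face}, and the other two are \emph{mirrors}. The complement of all layers in $\partial N$ is connected, and its fundamental group maps onto $G$.

The four blocks with groups $\langle y_j,z_j\rangle$, and their cusp faces, are called \emph{special}. Choose one mirror in each special block, and join these four by a thickened tree to form a single mirror, the \emph{centre}. We choose the tree so that one lift of the centre meets the four standard lifts. Then the centre is aspherical, and its group is the free product of the $\langle y_j,z_j\rangle$.

All other mirrors introduced so far are \emph{leaves}. The leaves in the special blocks are $v_0,\dots,v_3$. The \emph{special mirrors} are these four and the centre.

Let $Z$ be the rest of $\partial N$, and let $Z^*$ be $Z$ with its boundary components coned off. We name the cone points after the adjacent mirrors. Choose a simplicial triangulation $\cT_0$ of $Z^*$ with the following properties.
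\begin{itemize}
\item[(T1)] It contains a $3$-ball $D$ with all leaves among its boundary vertices, and some lift of $D$ contains the standard lifts of all leaves.
\item[(T2)] The ball $D$ contains tetrahedra $\tau_0=v_0v_1v_2v_3$, $v_0xv_1v_2$ and $v_0xv_2v_3$, whose union meets $\partial D$ only in $v_0,\dots,v_3$.
\item[(T3)] The only edges between cone points are those of $\tau_0$.
\end{itemize}
To find it, let $D$ be a tapered neighbourhood of a suitable tree ending at the leaves. Triangulate $D$ and the stars of the cone points first. Then use that a triangulation of the boundary of a compact $3$-manifold extends to its interior, and finally subdivide unwanted edges.

Let $\cT_1$ arise from $\cT_0$ by stellar subdivision of every tetrahedron except $\tau_0$. Let $\cT$ arise from $\cT_1$ in the same way.

Consider the standard cubical subdivision of $\cT$. Its cells are the intervals $[\sigma,\sigma']$ of simplices. Star its squares and cubes, but not its edges. The resulting simplicial complex is flag, because a cubical edge whose endpoints lie in a cube lies in that cube. Its dual cells divide $Z$ into faces; the cell dual to a cone point is replaced by the corresponding leaf or by the centre. The faces are as follows:
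\begin{itemize}
\item a \emph{black} mirror for each vertex and each triangle of $\cT$;
\item a \emph{white} mirror for each edge and each tetrahedron;
\item a \emph{grey} mirror for each cube $[v,\tau]$;
\item a cusp face for each square.
\end{itemize}
Mirrors of the same colour are disjoint, and so are cusp faces. The cusp face of a square is a cube with one pair of opposite mirrors of each colour:
\[\begin{array}{c|ccc}
\text{square}&\text{black}&\text{white}&\text{grey}\\\hline
[p,pqr]&p,\ pqr&pq,\ pr&[p,\tau],\ [p,\tau']\\{}
[pq,pqrs]&pqr,\ pqs&pq,\ pqrs&[p,pqrs],\ [q,pqrs]
\end{array}\]
Here $\tau,\tau'$ are the two tetrahedra containing $pqr$.

We make one modification. For $i=1,2,3$ put $f_i=v_0xv_i$. We merge the mirror $f_i$ and the cusp face $[v_i,f_i]$ into the mirror $v_i$, and we call $f_i$ a \emph{merged triangle} with \emph{target} $v_i$. This only adds a finger to $v_i$.

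The nerve remains flag. Indeed, the faces meeting $v_i$ but not $f_i$ are edges, squares and cubes at $v_i$ which are not contained in $f_i$, respectively do not contain it. The faces meeting $f_i$ but not $v_i$ are the edge $v_0x$, the two tetrahedra containing $f_i$, and the squares and cubes containing $f_i$ but not $v_i$. No face of the first kind meets one of the second. It also follows that every non-empty intersection of two or more faces inside $Z$ is still a cell.

\begin{defn}
A pair of opposite mirrors of a cusp face $F$ of $\widetilde N$ is \emph{isolated} if the only faces of $\widetilde N$ meeting both of them are $F$ and mirrors meeting $F$.
\end{defn}

\begin{lem}\label{lem:iso}
The lifts of the following pairs are isolated:
\begin{enumerate}
\item the two mirrors of the cusp face in any block;
\item all grey pairs, and all white pairs consisting of two edges;
\item black pairs consisting of two triangles which are not merged;
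\item black pairs $\{p,f\}$ with $f$ not merged, unless $p$ is the target of a merged triangle lying in a common tetrahedron of $\cT$ with $f$;
\item the black pairs of the squares $[v_0,f_i]$.
\end{enumerate}
\end{lem}

\begin{proof}
Case 1 follows from (T3). For the other cases we first work in $N$. Before the merging, the table shows that every pair has no common neighbours except its square and the other four mirrors of that square.

The merged mirror $v_i$ becomes a new common neighbour of a pair only if one member meets the old $v_i$ but not $f_i$, and the other meets $f_i$ but not the old $v_i$. By the two lists above, this does not happen for two cubes sharing a square or for two edges of a triangle. Pairs as in case 3 are not affected at all.

In case 4 with $p=v_i$, any new common neighbour meets both $f_i$ and $f$. If these triangles do not lie in a common tetrahedron, it is a common edge. This edge contains $v_i$, so it is not new. In case 5, the only face meeting $v_0$ and the old $v_i$ is the edge $v_0v_i$, which belongs to the square.

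These statements lift to $\widetilde N$ whenever the two lifted mirrors have no common stabilizer. This is clear if one of them is a ball. In case 5 the stabilizers are $\langle y_0,z_0\rangle$ and $\langle y_i,z_i\rangle$ up to simultaneous conjugation, by (T1).
\end{proof}

Now reflect $N$ in its mirrors, using one generator of $(\IZ/2)^3$ for each colour. This gives a compact orientable manifold
\[\widehat M=\big((\IZ/2)^3\times N\big)/\!\sim,\]
whose boundary consists of $3$-tori.

Let $W$ be the right-angled Coxeter group on the mirrors of $\widetilde N$; we use the same symbol for a mirror and its reflection. The mirrors of $\widetilde N$ and their non-empty intersections are contractible, and their nerve is flag. By Davis's theorem \cite[Chapters 8, 9 and 11]{Davis}, the space $(W\times\widetilde N)/\!\sim$ is therefore contractible. It is the universal cover of $\widehat M$, and
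\[\pi_1\widehat M=\ker\big(W\rtimes G\to(\IZ/2)^3\big).\]
The copies of $\widetilde N$ are \emph{chambers}, and the fixed sets of reflections are \emph{walls}.

The boundary tori are $\pi_1$-injective. The group of the torus at a cubical cusp face has the three products of opposite mirrors as a basis. At a block, a basis consists of the product of the two mirrors and the two generators of the block.

\subsection{Slopes}

For each cusp face we choose two of these basis elements, a \emph{marker} $\mu$ and an \emph{output} $\xi$. Given $k\ge1$, we fill every boundary torus with $D^2\times T^2$ along a slope $\xi\mu^{\pm k}$, with arbitrary signs. The result $M_k$ is a closed orientable PL $4$-manifold, and hence smoothable.

At the $j$th special cusp face we take $\mu=y_j$, and $\xi$ is the product of the two mirrors. At the block of $\langle a_x,w\rangle$ we take $\xi=a_x$, and $\mu$ is the product of the two mirrors.

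\begin{prop}\label{prop:gen}
The markers and outputs of the cubical cusp faces can be chosen so that every marker is the product of an isolated pair, and so that the root letters generate $\pi_1M_k$ for every $k$.
\end{prop}

\begin{proof}
Call a subgroup $\Lambda\le\pi_1\widehat M$ \emph{admissible} if it contains the root letters and, for each cusp face of $\widetilde N$, one of the elements $\xi\mu^{\pm k}$. For mirrors $s,s'$ of $\widetilde N$ of the same colour, write $s\approx s'$ if $ss'\in\Lambda$. This is an equivalence relation. If the marker pair of a cubical cusp face is equivalent, then so is its output pair.

We will make the choices so that the following holds:
\begin{itemize}
\item[($*$)] an admissible subgroup contains $G$, and any two mirrors of the same colour are equivalent.
\end{itemize}
We write, for example, ``white $\to$ grey'' if the white pair is the marker and the grey pair is the output. A mirror is \emph{known} once it has been shown to be equivalent to a fixed mirror of its colour.

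\emph{The first tetrahedron.} We work in the lift of $D$ from (T1). The special slopes show that $v_0,\dots,v_3$ are equivalent to the centre, and hence to each other. Now use the following squares, in this order:
\[\begin{array}{l|l|l}
\text{squares}&\text{choice}&\text{conclusion}\\\hline
[v_0,f_i]&\text{black}\to\text{white}&v_0v_1\approx v_0v_2\approx v_0v_3\\{}
[v_0,v_0v_iv_j]&\text{white}\to\text{black}&v_0v_iv_j\text{ known}\\{}
[v_1,v_0v_1v_2],\,[v_2,v_0v_2v_3],\,[v_3,v_0v_1v_3]&\text{black}\to\text{white}&\text{all edges known}\\{}
[v_0v_i,\tau_0]&\text{black}\to\text{grey}&\text{all cubes known}\\{}
[v_1v_2,\tau_0]&\text{grey}\to\text{black}&v_1v_2v_3\text{ known}\\{}
[v_1v_3,\tau_0]&\text{grey}\to\text{white}&\tau_0\text{ known}
\end{array}\]
Thus all mirrors belonging to $\tau_0$ are known, and no square of the triangle $v_1v_2v_3$ has been used. All markers are isolated by Lemma~\ref{lem:iso}, since no $f_i$ lies in a common tetrahedron of $\cT$ with a face of $\tau_0$.

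\emph{Entering a tetrahedron.} Let $\tau=pqrs$ be a tetrahedron of $\cT$. Suppose that all mirrors of the tetrahedron on the other side of $pqr$ are known. Use the following squares:
\[\begin{array}{l|l|l|l}
\text{(a)}&[p,pqr],\,[q,pqr],\,[r,pqr]&\text{white}\to\text{grey}&[p,\tau],[q,\tau],[r,\tau]\text{ known}\\
\text{(b)}&[pq,\tau],\,[pr,\tau],\,[qr,\tau]&\text{grey}\to\text{black}&pqs,prs,qrs\text{ known}\\
\text{(c)}&[ps,\tau]&\text{black}\to\text{grey}&[s,\tau]\text{ known}\\
\text{(d)}&[qs,\tau],\,[rs,\tau]&\text{grey}\to\text{white}&qs\approx\tau\approx rs\\
\text{(e)}&[p,pqs],\,[q,pqs]&\text{black}\to\text{white}&ps,qs\text{ known}\\
&[s,pqs]&\text{white}\to\text{black}&s\text{ known}
\end{array}\]
Then all mirrors of $\tau$ are known. Step (e) can be omitted if $s$, $ps$ and $qs$ are known already.

Now let $abcd\ne\tau_0$ be a tetrahedron of $\cT_1$, with barycentre $o$, which we enter through an unmerged triangle $abc$. It has at most one merged face. If it has one, we name the vertices so that this face is $abd$ and its target is not $b$. Apply the above rule with
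\[(p,q,r,s)=(b,c,a,o),\quad(o,b,a,d),\quad(o,a,c,d),\quad(o,c,d,b),\]
omitting (e) the last two times.

This uses squares of the six different triangles $abc$, $bco$, $abo$, $bdo$, $aco$ and $cdo$, and it makes all mirrors in $abcd$ known. The black markers in (c) are pairs of triangles containing $o$. Those in (e) are $\{b,bco\}$, $\{c,bco\}$, $\{o,bdo\}$ and $\{b,bdo\}$. All markers are isolated by Lemma~\ref{lem:iso}.

\emph{All tetrahedra.} The three triangles $f_i$ and the three faces of $\tau_0$ at $v_0$ form a cone which meets $\partial D$ in four points. So they do not separate $D$. Choose a spanning tree of the dual graph of $\cT_1$ which crosses none of these six triangles and restricts to a spanning tree in $D$. Enter the tetrahedra along this tree, starting from $\tau_0$.

For each triangle of $\cT_1$ which is neither crossed by the tree nor interior to $D$, choose white $\to$ grey at one of its squares. At all squares not yet mentioned choose grey $\to$ black. No square has received two instructions.

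We have shown that all mirrors in a fundamental domain $\mathcal D$ containing the lift of $D$ are known. This includes the standard lifts of the leaves, so $\Lambda$ contains all $a_x$. By Proposition~\ref{prop:G}, it contains $G$. Hence $\approx$ is $G$-invariant.

Two translates of $\mathcal D$ which meet along a triangle share black and white mirrors. Their grey mirrors are linked by the square chosen on this triangle. Since the preimage of $Z$ in $\widetilde N$ is connected, ($*$) follows.

\emph{Conclusion.} Let $\Lambda$ be the preimage in $\pi_1\widehat M$ of the subgroup of $\pi_1M_k$ generated by the root letters. Choose three mutually intersecting mirrors of $\widetilde N$. They generate a group $\Phi\cong(\IZ/2)^3$ with $W\rtimes G=\pi_1\widehat M\rtimes\Phi$. Every conjugate $\Lambda^\phi$, $\phi\in\Phi$, contains the required slopes.

If $\Lambda^\phi$ is admissible and $s$ is one of the three mirrors, then ($*$) shows that $\Lambda^\phi$ contains $sgs=(s\cdot gsg^{-1})g$ for all $g\in G$. So $\Lambda^{\phi s}$ is admissible too. Hence all $\Lambda^\phi$ are admissible. It follows that $\Lambda$ contains all $\Phi$-conjugates of $G$ and of the products of two mirrors of the same colour. These generate $\pi_1\widehat M$.
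\end{proof}

\section{Asphericity}\label{sec:asph}

It remains to show that $M_k$ is aspherical for large $k$. The main step is to exclude planar surfaces in $\widehat M$ which are bounded by slopes. In this section, constants in $O(\cdot)$ may depend on $N$ and its faces, but not on $k$ or on the surface.

\subsection{Cutting planar surfaces}

Let $Q$ be a compact connected planar surface with $\nu\ge1$ vertices on its boundary, at least one on each component. Cut it along disjoint arcs and circles which avoid the vertices, and none of which cuts off a disc without vertices. The vertices of a piece are the old vertices, the endpoints of the arcs, and one point on each circle.

A piece is \emph{plain} if it has no old vertex and is either a rectangle between two arcs or an annulus between two circles.

\begin{lem}\label{lem:cut}
The pieces which are not plain have $O(\nu)$ vertices in total.
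\end{lem}

\begin{proof}
We may assume that there is at least one cut. Give a piece with $i$ old vertices and $j$ endpoints of arcs the weight $i+j/4-\chi$. The weights add up to $\nu-\chi(Q)\le2\nu$. Plain pieces have weight zero. Every other piece has weight at least $1/2$, and its number of vertices is at most a constant multiple of its weight.
\end{proof}

We will cut along preimages of walls, or of edge spaces in a graph of spaces. These are $\pi_1$-injective in an aspherical space, so circles bounding discs can be removed by a homotopy. An arc cannot cut off a disc without vertices if the lift of each side crosses every wall, or lifted edge space, at most once. We call such sides \emph{taut}.

\subsection{Planar surfaces bounded by slopes}

\begin{defn}
A \emph{meridian} is a loop in $\partial\widehat M$ which is a non-zero multiple of a filling slope. A map $(\Sigma,\partial\Sigma)\to(\widehat M,\partial\widehat M)$ of a compact surface is \emph{reduced} if no essential embedded arc in $\Sigma$ is homotopic into $\partial\widehat M$ relative to its endpoints.
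\end{defn}

Thus the lift of an essential arc in a reduced surface joins two different boundary components of the universal cover.

\begin{prop}\label{prop:planar}
For large $k$ there is no reduced connected planar surface whose boundary consists of $m\ge1$ meridians and one further loop in $\partial\widehat M$.
\end{prop}

\begin{proof}
Suppose $\Sigma\subset S^2$ is such a surface, and place $\infty$ in the disc bounded by the further loop. Homotope each boundary curve in its torus to a product of three straight sides, one in each coordinate direction. The lift of a boundary curve then crosses every wall at most once. In particular, an arc which lies in a wall and has its endpoints on $\partial\Sigma$ is essential.

\emph{Step 1: decomposition.} We cut $\Sigma$ four times: along the white walls, the grey walls, the walls of the non-special black mirrors, and the walls of the special mirrors. Before each cut we make the sides of each piece taut. A side lying in a wall is made taut inside the part of the wall left by the earlier cuts, by letting it follow a minimal gallery. This is possible because special subgroups of $W$ are convex.

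Each resulting \emph{chamber piece} maps to $N\simeq X''$, and each of its sides is a path in a single face. Such a path is homotopic to a loop in the group of this face, preceded and followed by paths of bounded length. The group of the face is trivial, or lies in some $E_P$, or belongs to a special face. In the last case we write the loop as a word in the $y_j^{\pm1}$ and $z_j^{\pm1}$, spelled in root letters, and call it a root side. On a special wall we use the same word for the two adjacent pieces. On a meridian of the $j$th special cusp the word is a power of $y_j$ with exponent at least $k$ in absolute value.

Every generator of $G$ lies in some $E_P$. So after multiplying the number of sides by $O(1)$, every side is a root side or a loop in some $E_P$. A circle in a special wall is a single root side.

A plain annulus of the fourth cut is \emph{flat} if it is homotopic into $R$ relative to its boundary. We map it into $R$ and give it a diagram without strands.

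All other chamber pieces are cut twice more. We first cut along the edge spaces $X_P'$ of $X''$, after putting a vertex in the middle of each loop in $E_P$. We then cut the pieces mapping to $X'$ along the edge spaces with groups $A_J$, after making their sides taut inside the $X_P'$. Root sides are not crossed by these cuts. The pieces which now map to $X$ have only root sides and $P$-sides. We choose a minimal diagram on each of them.

\emph{Step 2: passing to a pocket.} If none of these diagrams has a pocket, put $\Sigma^*=\Sigma$. Otherwise choose a pocket which is minimal under inclusion among the pockets of all the diagrams, and let $\Sigma^*$ be the part of $\Sigma$ inside it. In the second case the boundary of $\Sigma^*$ consists of meridians and one curve which is not crossed by any cut. We put a vertex on this curve.

Let $m^*$ be the number of meridians in $\Sigma^*$. Then $m^*\ge1$. Otherwise the pocket would contain no cutting curve, hence no side, and Lemma~\ref{lem:count} would show that it contains no strand either.

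From now on we work in $\Sigma^*$, and ``plain'' refers to this surface. It has $O(m^*)$ vertices, and Lemma~\ref{lem:count} applies to the part of each diagram that lies in it. Let $m_2$ be the number of its meridians at special cusps, and put $m_1=m^*-m_2$.

\emph{Step 3: $km_1=O(m^*)$.} For this step we forget the decomposition, and cut $\Sigma^*$ along the walls of one colour only. Consider a meridian whose marker is a product $pq$ of mirrors of this colour. Its side in the marker direction contains at least $2k-1$ segments between consecutive walls. We claim that none of them lies on a plain rectangle.

Otherwise, lift the rectangle so that the segment runs from $p$ to $q$ in a cusp face $F$ of the base chamber. The opposite segment runs between the same two walls, in a cusp face $F'$ of some chamber $g\widetilde N$ with $g\in W$. Different generators of a right-angled Coxeter group are not conjugate. So $F'$ also meets the mirrors $p$ and $q$, and $g$ commutes with both. Hence $g$ is a product of mirrors which meet both $p$ and $q$.

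Since the pair is isolated, $F'=F$ and $g$ is a product of mirrors meeting $F$. So the two segments lie in the same boundary component of the universal cover. They are joined by an arc in a wall, and this contradicts reducedness.

This proves the claim. Lemma~\ref{lem:cut}, applied to each of the three colours, gives $km_1=O(m^*)$.

\emph{Step 4: tracks.} Return to the decomposition of Step 1. A special meridian contains at least $2k$ letters $c_j$ and $c_j'$, which alternate, and a track starts at each of them. When a track reaches a root side on a special wall, we continue it in the adjacent piece.

Lift such a track to the universal cover. In each chamber it stays with a single coset of $\langle y_j,z_j\rangle$, that is, with a single special cusp face. If it reaches a wall, this cusp face meets the wall, and the track continues with the reflected cusp face. So it stays with one boundary component of the universal cover.

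By reducedness, it cannot end on another boundary curve of $\Sigma$. It cannot return to its own meridian either, since tracks are co-oriented and all letters on the meridian have the same sign. Nor can it cross the boundary of a pocket, which consists of bands and strands. So it ends on a strand or on a $P$-side in $\Sigma^*$.

Next we show that a track cannot cross a plain piece of the fourth cut from one wall to the other, unless this piece is flat.

If the piece is an annulus, cut it open along the track. We get a disc whose boundary is homotopic into $R$. Since $R$ is $\pi_1$-injective and $X''$ is aspherical, the annulus is flat.

If the piece is a rectangle, its two walls are different, by tautness, and both meet the special cusp face $F$ belonging to the track. So they are the two mirrors of $F$. By Lemma~\ref{lem:iso}, no face other than $F$ meets both. Hence the other two sides of the rectangle lie on $\partial\Sigma$ and in $F$. Again this contradicts reducedness.

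\emph{Step 5: $km_2=O(m^*)$.} The tracks from special meridians start in chamber pieces which arise by taking a non-plain piece at each of the four cuts, and they cross only special walls. By Lemma~\ref{lem:cut}, these pieces have $O(m^*)$ sides in total. By Step 4, the tracks visit only these pieces, flat annuli, and at most one further plain piece for each of these sides.

The last two cuts leave all root sides in non-plain pieces. So, apart from flat annuli, where no track ends, our tracks lie in diagrams with $O(m^*)$ sides in total. By Lemma~\ref{lem:count}, the strands of these diagrams have total length $O(m^*)$. Hence $O(m^*)$ of the tracks end on strands.

The other tracks are disjoint arcs from at most $m^*$ meridians to $O(m^*)$ different $P$-sides. They fall into $O(m^*)$ classes of parallel arcs. No $P$-side contains both $c_j$ and $c_j'$. So between two neighbouring arcs of one class there starts a track which ends on a strand. Thus these tracks are also $O(m^*)$ in number, and $km_2=O(m^*)$.

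Steps 3 and 5 give $km^*=O(m^*)$. Since $m^*\ge1$, this is false for large $k$.
\end{proof}

\subsection{Proof of the main theorem}

Fix $k$ as in Proposition~\ref{prop:planar}, and write $M=M_k$.

\begin{lem}\label{lem:pi2}
The core tori of the fillings are $\pi_1$-injective in $M$, and $\pi_2M=0$.
\end{lem}

\begin{proof}
By transversality, a disc or sphere in $M$ can be arranged to send finitely many disjoint discs, called holes, into the fillings, and the rest into $\widehat M$. The fillings are aspherical. So if the number of holes is minimal, their boundaries are meridians. If an essential arc is homotopic into $\partial\widehat M$, we may assume that a neighbourhood of it maps there.

Suppose a loop in $\partial\widehat M$ bounds a disc in $M$ but is not a multiple of the slope. Choose such a loop and disc with the least number $m$ of holes. Then $m\ge1$, since the boundary tori are $\pi_1$-injective in $\widehat M$. By Proposition~\ref{prop:planar} there is an essential arc mapping to $\partial\widehat M$. There are three cases.
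\begin{itemize}
\item If it joins two different boundary curves, we merge them and obtain a counterexample with fewer holes.
\item If it joins the outer curve to itself, it splits the disc into two discs with fewer holes, and one of them is a counterexample.
\item If it joins a hole to itself, then together with this hole it encloses a disc with between $1$ and $m-1$ holes. By minimality, the boundary of this disc is null-homotopic in the filling. We can then absorb the disc into the hole.
\end{itemize}
Each case contradicts the choice of $m$. This proves the first claim.

Now take an essential sphere with the least number $m$ of holes. Since $\widehat M$ is aspherical with $\pi_1$-injective boundary, $m\ge2$. Proposition~\ref{prop:planar} again gives an essential arc mapping to $\partial\widehat M$. If it joins two holes, we merge them. If it joins a hole to itself, we obtain an annulus in a filling. By the first claim its boundary circles are null-homotopic in this filling. So our sphere is a sum of spheres with fewer holes. Both cases contradict minimality.
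\end{proof}

\begin{proof}[Proof of the main theorem]
The graph $\Theta$ is realized in $\pi_1M$, by Proposition~\ref{prop:G}, and the root letters generate $\pi_1M$, by Proposition~\ref{prop:gen}. So Proposition~\ref{prop:small} applies to $M$.

By Lemma~\ref{lem:pi2}, the group $\pi_1M$ is infinite and $H_2(\widetilde M)=0$. In particular $H_4(\widetilde M)=0$. It remains to consider $H_3(\widetilde M)\cong H^1_c(\widetilde M;\IZ)$.

A class in this group is represented by the reduction modulo $\IZ$ of a bounded function $\phi\colon\widetilde M\to\IR$ which is locally constant and integer-valued outside a compact set. Outside a sufficiently large neighbourhood of this set, $\phi$ has an arbitrarily small Lipschitz constant. Extend this restriction to $\widetilde M$ with the same constant. We obtain a representative $\widetilde M\to S^1$ of the same class with arbitrarily small Lipschitz constant. By Proposition~\ref{prop:small} with $d=0$, the class is zero. Hence $\widetilde M$ is contractible.

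So $M\times T^{n-4}$ is a closed, orientable, smooth, aspherical $n$-manifold. Let $\varepsilon$ be given by Proposition~\ref{prop:small} with $d=n-4$. Then every $\varepsilon$-Lipschitz map from a connected covering of $M\times T^{n-4}$ to $S^n$ which is constant outside a compact set is homotopic, with compact support, to a map factoring through a manifold of dimension $n-4$. It therefore has degree zero, and $M\times T^{n-4}$ is not enlargeable.
\end{proof}

The torus mentioned in Application B is the core of any one of the fillings.

\end{document}
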